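\documentclass{article}
\usepackage{amsmath,amssymb}
\def\R{{\bf R}}\def\C{{\bf C}}
\def\Re{\mathop{\rm Re}}\def\Im{\mathop{\rm Im}}\def\tr{\mathop{\rm tr}}
\begin{document}
\title{On Singular Homogeneous Solutions of Fully Nonlinear Elliptic Equations in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the equation
$$F(D^2u)=0\leqno(1)$$
for a function $u$ on a domain of $\R^n$. The operator $F$ is defined on the space $S^2(\R^n)$ of symmetric matrices and is {\it uniformly elliptic}: for some $C\ge1$,
$$C^{-1}\tr N\le F(M+N)-F(M)\le C\tr N\quad\hbox{whenever }N\ge0.\leqno(2)$$
For differentiable $F$ this means $C^{-1}I\le DF\le CI$. Solutions of class $C^2$ are called {\it classical}.

In a ball $B$ and for continuous $\varphi$, the Dirichlet problem
$$F(D^2u)=0\ \hbox{ in }B,\qquad u=\varphi\ \hbox{ on }\partial B\leqno(3)$$
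has exactly one viscosity solution. It is classical if $n=2$ [N] or if $F$ is convex [CC]. Nadirashvili and Vl\u adu\c t [NV2] showed that it is also classical for axially symmetric data, when $F$ is a Hessian operator, that is, depends only on the eigenvalues. Chu [C1] extended this to other symmetries, including all solutions of the form $U(|x'|,|x''|)$.

Equation (1) is invariant under the rescaling $u(x)\mapsto r^{-2}u(rx)$. Its basic singularities are therefore the solutions which are homogeneous of order two and are not quadratic forms. They play the role that cones play for minimal surfaces. Such solutions were found for $n=12$ in [NV1], for $n=5$ in [NTV], in infinite families of dimensions $n\ge5$ in [C1], [C2], and for the special Lagrangian equation with $n=5$ in [BOS]. For $n=3$ they are excluded by a theorem of Han, Nadirashvili and Yuan [HNY].

For $n=4$, the main theorem of [NV3] states that a solution which is homogeneous of order two and real analytic away from the origin is a quadratic polynomial. Five has since been regarded as the least possible dimension. In [C2] even the existence of a nonclassical solution in $\R^4$ is listed as open.

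The purpose of this paper is to prove that the least dimension is four.

\medskip
{\bf Theorem 1.} {\it
{\rm(i)} There exist a real analytic uniformly elliptic operator $F$ on $S^2(\R^4)$ and a viscosity solution $u$ of $(1)$ in $\R^4$ which is homogeneous of order two, is real analytic in $\R^4\setminus\{0\}$, and is not a quadratic form.

{\rm(ii)} There is a nonempty open set ${\cal U}\subset C^3(S^3)$ such that, for every smooth $\varphi\in{\cal U}$, the function $|x|^2\varphi(x/|x|)$ is not a quadratic form and is a viscosity solution in $\R^4$ of a uniformly elliptic equation $(1)$ with $F\in C^\infty$. In particular, $\varphi$ can be a polynomial.}

\medskip
{\bf Corollary.} {\it The least $n$ for which a smooth uniformly elliptic equation $(1)$ in $\R^n$ has a nonquadratic solution, homogeneous of order two and smooth away from the origin, is $n=4$. In the unit ball of $\R^4$ there is a problem $(3)$ with smooth $F$ and polynomial $\varphi$ which has no classical solution.}

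\medskip
{\bf Remark.} Theorem 1 contradicts the statement of [NV3] quoted above. For this reason every computation is written out below; none needs a computer. That statement has been used to exclude graphical special Lagrangian cones in $\C^4$, see the introduction of [MS]. We do not decide that question, but it now requires an argument specific to that equation. We do not claim that our $F$ is a Hessian operator.

\medskip
As in [NV1], we look for a function whose Hessians at any two points of the sphere have an indefinite difference, and construct $F$ afterwards. Write $\R^4=\C^2\ni(z,y)$. A suitable function $U(|z|,|y|)$ has this property, apart from antipodal pairs, everywhere except on the axes $\{y=0\}$ and $\{z=0\}$. By the results of [NV2], [C1], this defect cannot be repaired within the symmetric class. We repair it by a small perturbation that twists along each axis. Near an axis the perturbed function is, up to a linear change of variables and a quadratic form,
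$$v(z,y)=\frac{|y|^4}{4|z|^2}+\frac{\Re(\bar zy^2)}{|z|}.\leqno(4)$$
The key fact is that $v$ satisfies the identity
$$|v_{yz}|^2+3|v_{y\bar z}|^2=v_{y\bar y}\,(1+4v_{z\bar z}).$$

\section{Proof of Theorem 1}

We use three known results. The first two are standard, see [GT], [M]. The third is from [HNY] and is needed only for the Corollary.

\medskip
{\bf Proposition 1.} {\it Let $L$ be a second-order linear elliptic operator on $S^3$ with smooth coefficients, and let $0<\alpha<1$. Then $L:C^{2,\alpha}(S^3)\to C^\alpha(S^3)$ has a finite-dimensional kernel, and its range consists of the functions $L^2$-orthogonal to a certain finite-dimensional space of smooth functions.}

\medskip
{\bf Proposition 2.} {\it If $F$ is real analytic and satisfies $(2)$, then every $C^{2,\alpha}$ solution of $(1)$ is real analytic.}

\medskip
{\bf Proposition 3.} {\it Let $a_{ij}$ be bounded, measurable and uniformly elliptic in $\R^3$. Every $W^{2,2}_{loc}$ solution of $\sum a_{ij}f_{ij}=0$ which is homogeneous of order one is linear.}

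\medskip
From now on ``homogeneous'' means positively homogeneous of order two. Let $u$ be homogeneous and of class $C^3$ in an open cone $K\subset\R^4\setminus\{0\}$. We call $u$ {\it hyperbolic} in $K$ if, for $x,x'\in K$ and $e\in\R^4$,

\smallskip
(H1) $D^2u(x)\ge D^2u(x')$ only when $x'$ is a positive multiple of $x$;

(H2) $\partial_eD^2u(x)\ge0$ only when $e$ is a multiple of $x$.

\smallskip\noindent
This property is preserved by invertible linear changes of variables, by multiplication by a positive constant, and by addition of a quadratic form.

Every real quadratic form $q$ of the vector $\xi=(\zeta,\eta)\in\C^2$ can be written as
$$\tfrac12q(\xi,\xi)=h|\zeta|^2+k|\eta|^2+2\Re(a\eta\zeta+b\eta\bar\zeta)+\Re(g\zeta^2+p\eta^2),$$
with $h,k$ real. For $q=D^2v$ the coefficients are the Wirtinger derivatives
$$h=v_{z\bar z},\quad k=v_{y\bar y},\quad a=v_{yz},\quad b=v_{y\bar z},\quad g=v_{zz},\quad p=v_{yy}.$$
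If $q\ge0$, then
$$|p|\le k,\qquad |a|^2\le kh,\qquad |b|^2\le kh.\leqno(2.1)$$
The first inequality follows by taking $\zeta=0$. The other two follow by averaging $q$ over the circles $(e^{-i\theta}\zeta,e^{i\theta}\eta)$ and $(e^{i\theta}\zeta,e^{i\theta}\eta)$.

\medskip
{\bf Lemma 1.} {\it The function $v$ given by $(4)$ is hyperbolic in $\{z\ne0\}$.}

\medskip
{\it Proof.} Since $D^2v$ is constant along rays, it suffices to consider points of the cylinder $|z|=1$ and vectors $e$ tangent to it. We have
$$v_y=\frac{y\bar y^2}{2|z|^2}+\frac{y\bar z}{|z|}.$$
Put $Z=\bar zy^2$. On the cylinder, differentiation gives
$$\begin{array}{c}
k=|y|^2=|Z|,\qquad 4h=|Z|^2-\Re Z,\qquad p=\bar z\,(1+\bar Z/2),\\[4pt]
2a=-\bar z^2y\,(1+\bar Z),\qquad 2b=y\,(1-\bar Z).
\end{array}\leqno(2.2)$$
Let $V=(a,\sqrt3\,b)\in\C^2$. From (2.2),
$$|V|^2=k(1+4h),\qquad |a|^2-|b|^2=k\Re Z.\leqno(2.3)$$
For $k>0$ we also use the quantity
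$$J=16\,\frac ak\Big(\frac bk\Big)^3=-\frac{Z^2(1-\bar Z^2)(1-\bar Z)^2}{|Z|^4}.$$
It is a function of $V/k$, and also a smooth function of $Z\ne0$. If $\Re Z=0$, then $Z^2=\bar Z^2=-k^2$. Hence
$$\Re J=k^{-2}-k^2\quad\hbox{when }\Re Z=0.\leqno(2.4)$$

{\it Step 1. The map $(z,y)\mapsto(k,h,a,b,p)$ is an injective immersion of the cylinder.} We have $\Re Z=k^2-4h$. Moreover $-4ab\bar p=Z(1+Z/2)(1-\bar Z^2)$, so
$$-4\Im(ab\bar p)=(1+\Re Z+k^2)\Im Z.$$
The bracket equals $|Z+1/2|^2+3/4>0$. Thus $Z$ is a smooth function of $(k,h,a,b,p)$. Where $Z\ne-2$ we recover the point by
$$\bar z=p/(1+\bar Z/2),\qquad y=b-z^2a.$$
Near $Z=-2$ we recover it by $y=2b/(1-\bar Z)$ and $\bar z=Z/y^2$. These formulas are smooth, which proves the claim.

\smallskip
{\it Step 2. Condition {\rm(H1)}.} Let $D^2v(x)\ge D^2v(x')$. Primes denote values at $x'$, and $[f]=f(x)-f(x')$. Applying (2.1) to the difference of the Hessians, we get $[k]\ge0$ and
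$$|[V]|^2\le4[k][h],\quad\hbox{with equality only if }|[a]|=|[b]|.\leqno(2.5)$$

If $[k]=0$, then $[p]=[a]=[b]=0$ by (2.1). Also $[h]=0$: this follows from (2.3) if $k>0$, and from (2.2) if $k=0$. Step 1 gives $x=x'$.

Suppose that $[k]>0$. If $k'=0$, then $V'=0$ and $h'=0$, and (2.5) reads $|V|^2\le4kh=|V|^2-k$, which is false. So $k'>0$. By (2.3) we have $4[h]=[\,|V|^2/k\,]$, and expanding both sides shows that
$$4[k][h]=|[V]|^2-kk'\,\big|[V/k]\big|^2.$$
Comparison with (2.5) gives $V/k=V'/k'$ and $|[a]|=|[b]|$. Then $[V]$ is a positive multiple of both $V$ and $V'$. Hence $|a|=|b|$ and $|a'|=|b'|$, so $\Re Z=\Re Z'=0$ by (2.3). But $V/k=V'/k'$ also gives $J=J'$. The right side of (2.4) is strictly decreasing, so $k=k'$, a contradiction.

\smallskip
{\it Step 3. Condition {\rm(H2)}.} Let $\partial_eD^2v(x)\ge0$, and denote $\partial_e$ by a dot. By (2.1), $\dot k\ge0$ and
$$|\dot V|^2\le4\dot k\dot h,\quad\hbox{with equality only if }|\dot a|=|\dot b|.$$

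If $\dot k=0$, then $\dot p=\dot a=\dot b=0$. Also $\dot h=0$: this follows from (2.3) if $k>0$, while $h$ vanishes to second order on $\{y=0\}$. Step 1 gives $e=0$.

Suppose that $\dot k>0$. Then $y\ne0$, and (2.3) yields
$$4\dot k\dot h=|\dot V|^2-k^2\,|\partial_e(V/k)|^2.$$
Hence $\partial_e(V/k)=0$ and $|\dot a|=|\dot b|$. As before, $|a|=|b|$ and $\Re Z=0$ at $x$. The function $\Re Z/k=|a/k|^2-|b/k|^2$ has zero derivative along $e$, so $\Re\dot Z=0$. Thus $\dot Z$ is tangent to the imaginary axis, and (2.4) gives
$$\Re\dot J=-2(k^{-3}+k)\,\dot k\ne0.$$
This contradicts $\partial_e(V/k)=0$. \hfill$\square$

\medskip
We now define the symmetric function. Put $\rho=|y|^2/|z|^2\in[0,\infty]$. The planes $\{\rho=0\}$ and $\{\rho=\infty\}$ are the {\it axes}. Choose $G\in C^\infty[0,\infty)$ with $G''>0$ everywhere and
$$G(\rho)=\rho^2/4\ \hbox{ for }\rho\le1/2,\qquad G''(\rho)=1/(2\rho^3)\ \hbox{ for }\rho\ge2.$$
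Let $U(z,y)=|z|^2G(\rho)$. For some constants $c_0,c_1$,
$$U=\frac{|y|^4}{4|z|^2}\ \ (\rho\le1/2),\qquad
U=\frac{|z|^4}{4|y|^2}+c_0|z|^2+c_1|y|^2\ \ (\rho\ge2).\leqno(2.6)$$
So $U$ is even, homogeneous and smooth in $\R^4\setminus\{0\}$. For $x=(z,y)$ we write $x^*=(-iz,iy)$.

\medskip
{\bf Lemma 2.} {\it Let $x,x'\in S^3$.

{\rm(a)} If $D^2U(x)\ge D^2U(x')$, then either $x$ and $x'$ lie on the same axis, or $x'=\pm x$.

{\rm(b)} If $x$ is off the axes, $e\perp x$ and $\partial_eD^2U(x)\ge0$, then $e=0$.

{\rm(c)} If $x$ is off the axes and $q=\partial_eD^2U(x)$, then $qx=0$ and $q(x^*,x^*)=0$.}

\medskip
{\it Proof.} The chain rule gives
$$\tfrac12D^2U(x)(\xi,\xi)=\gamma(\rho)|\zeta|^2+\beta(\rho)|\eta|^2+\langle m(x),\xi\rangle^2,\leqno(2.7)$$
where $\langle\,,\rangle$ is the real scalar product and
$$\beta=G',\qquad\gamma=G-\rho G',\qquad
m(x)=\sqrt{2\rho G''}\,\Big(-\sqrt\rho\,\frac z{|z|},\ \frac y{|y|}\Big).$$
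The formula extends continuously to the axes, with $m=0$, $\beta(\infty)=c_1$ and $\gamma(\infty)=c_0$. We have $d\beta/d\rho=G''$ and $d\gamma/d\rho=-\rho G''$. Hence $\beta$ is strictly increasing and $\gamma$ is strictly decreasing on $[0,\infty]$.

(a) Test the inequality on a unit vector $(\zeta,0)\perp m(x)$. This gives $\gamma(\rho)\ge\gamma(\rho')$. A unit vector $(0,\eta)\perp m(x)$ gives $\beta(\rho)\ge\beta(\rho')$. Hence $\rho=\rho'$. If $0<\rho<\infty$, then $m(x)\otimes m(x)\ge m(x')\otimes m(x')$ and $|m(x)|=|m(x')|>0$. So $m(x')=\pm m(x)$, and $x'=\pm x$.

(b) Differentiating (2.7) along $e$, we get
$$\tfrac12\partial_eD^2U(x)(\xi,\xi)=G''\dot\rho\,(|\eta|^2-\rho|\zeta|^2)+2\langle m,\xi\rangle\langle\dot m,\xi\rangle.\leqno(2.8)$$
The vectors $(iz,0)$ and $(0,iy)$ are orthogonal to $m$. Testing on them gives $\dot\rho=0$. Then $\dot m\perp m$, so the nonnegative form (2.8) has zero trace and must vanish. Thus $\dot m=0$. So $\rho$, $z/|z|$ and $y/|y|$ all have zero derivative along $e$. Since $e\perp x$, we get $e=0$.

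(c) By the symmetry of third derivatives, $qx=(\partial_xD^2U)(x)\,e$. This vanishes because $D^2U$ is constant along rays. The second identity follows from (2.8), since $x^*\perp m$ and $|y|^2=\rho|z|^2$. \hfill$\square$

\medskip
Next we define the perturbation. Choose a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[2,\infty)$, such that $(1+\rho)\chi(\rho)-1$ has exactly one zero in $(0,\infty)$ and this zero is simple. Put
$$w(z,y)=\chi(\rho)\,\frac{\Re(\bar zy^2)}{|z|}+(1-\chi(\rho))\,\frac{\Re(\bar z^2y)}{|y|}.$$
This function is odd, homogeneous and smooth in $\R^4\setminus\{0\}$.

\medskip
{\bf Lemma 3.} {\it We have $D^2w(x)(x^*,x^*)=-7w(x)$. Off the axes, $\nabla w\ne0$.}

\medskip
{\it Proof.} Along the circle $(e^{-i\theta}z,e^{i\theta}y)$, both $\bar zy^2$ and $\bar z^2y$ are multiplied by $e^{3i\theta}$. At $\theta=0$ this circle has velocity $x^*$ and acceleration $-x$. Differentiating $w$ twice in $\theta$, we get
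$$-9w=D^2w(x^*,x^*)-\langle\nabla w,x\rangle=D^2w(x^*,x^*)-2w.$$

Off the axes, put $\psi_1=2\arg y-\arg z$ and $\psi_2=\arg y-2\arg z$. Then $(|z|,\rho,\psi_1,\psi_2)$ are local coordinates, and
$$w=|z|^2(f_1\cos\psi_1+f_2\cos\psi_2),\qquad f_1=\rho\chi,\quad f_2=1-\chi.$$
The functions $f_1,f_2$ are nonnegative and have no common zero for $\rho>0$. At a critical point of $w$, the derivatives in $\psi_1$, $\psi_2$ and $|z|$ give
$$f_1\sin\psi_1=f_2\sin\psi_2=f_1\cos\psi_1+f_2\cos\psi_2=0.$$
Hence $f_1=f_2>0$ and $\cos\psi_1=-\cos\psi_2=\pm1$. The derivative in $\rho$ then gives $df_1/d\rho=df_2/d\rho$. So $f_1-f_2=(1+\rho)\chi-1$ has a multiple zero, contrary to the choice of $\chi$. \hfill$\square$

\medskip
{\bf Lemma 4.} {\it For all small $\delta>0$, the function $u_\delta=U+\delta w$ is hyperbolic in $\R^4\setminus\{0\}$.}

\medskip
{\it Proof.} By (2.6),
$$u_\delta=\delta^2v(z,y/\sqrt\delta)\quad\hbox{in }K_0=\{\rho<1/2\},$$
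$$u_\delta=\delta^2v(y,z/\sqrt\delta)+c_0|z|^2+c_1|y|^2\quad\hbox{in }K_\infty=\{\rho>2\}.$$
By Lemma 1, $u_\delta$ is hyperbolic in $K_0$ and in $K_\infty$ for {\it every} $\delta>0$. Note that these two cones do not depend on $\delta$.

Suppose that (H2) fails for a sequence $\delta_j\to0$, at points $x_j\in S^3$ and unit vectors $e_j\perp x_j$. We may assume that $x_j\to x$ and $e_j\to e$. The points $x_j$ lie outside $K_0\cup K_\infty$, so $x$ is off the axes. In the limit $\partial_eD^2U(x)\ge0$, contradicting Lemma 2(b).

Suppose that (H1) fails for a sequence $\delta_j\to0$:
$$D^2u_{\delta_j}(x_j)-D^2u_{\delta_j}(x_j')\ge0,\qquad x_j,x_j'\in S^3,\quad x_j\ne x_j'.\leqno(2.9)$$
We may assume that $x_j\to x$ and $x_j'\to x'$. Then $D^2U(x)\ge D^2U(x')$. The points $x,x'$ do not lie on the same axis, since otherwise $x_j,x_j'$ would eventually both lie in $K_0$ or both in $K_\infty$. By Lemma 2(a), $x$ is off the axes and $x'=\pm x$.

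If $x'=x$, divide (2.9) by $|x_j-x_j'|$. Along a subsequence we obtain $\partial_eD^2U(x)\ge0$ for a unit vector $e\perp x$. This contradicts Lemma 2(b).

If $x'=-x$, put $\tilde x_j=-x_j'$. Since $U$ is even and $w$ is odd, (2.9) becomes
$$D^2U(x_j)-D^2U(\tilde x_j)+\delta_j\big(D^2w(x_j)+D^2w(\tilde x_j)\big)\ge0.$$
Divide by $|x_j-\tilde x_j|+\delta_j$. Along a subsequence we obtain
$$q=\partial_eD^2U(x)+2\sigma D^2w(x)\ge0,\qquad e\perp x,\quad\sigma\ge0,\quad|e|+\sigma=1.$$
By Lemma 2(c), Lemma 3 and Euler's identity,
$$qx=2\sigma\nabla w(x),\qquad q(x,x)=4\sigma w(x),\qquad q(x^*,x^*)=-14\sigma w(x).$$
The last two numbers are nonnegative, so $q(x,x)=0$. As $q\ge0$, this forces $qx=0$. Since $\nabla w(x)\ne0$, we get $\sigma=0$. Then $|e|=1$, and Lemma 2(b) is contradicted once more. \hfill$\square$

\medskip
Fix $\delta$ as in Lemma 4. There is $c>0$ such that $u=u_\delta$ satisfies
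$$\lambda_{\max}\big(D^2u(x)-D^2u(x')\big)\ge c\,|x-x'|\quad\hbox{for all }x,x'\in S^3.\leqno(2.10)$$
Otherwise, take a sequence of pairs violating (2.10) with constants tending to zero. If the limit points are distinct, (H1) fails. If they coincide, (H2) fails.

It remains to produce the equation. The next lemma is a version of the extension argument of [NV1]; we include a proof.

\medskip
{\bf Lemma 5.} {\it Let $u$ be homogeneous, smooth in $\R^4\setminus\{0\}$, and satisfy $(2.10)$. Then there is a uniformly elliptic $F\in C^\infty(S^2(\R^4))$ with $F(D^2u)=0$ in $\R^4\setminus\{0\}$.}

\medskip
{\it Proof.} By (2.10), $D^2u$ embeds $S^3$ onto a submanifold $\Sigma\subset S^2(\R^4)$ whose tangent spaces contain no nonzero semidefinite matrix. By separation of convex sets, each normal space of $\Sigma$ contains a positive definite matrix. A partition of unity then gives a smooth normal field $A>0$ on $\Sigma$. Let $\pi$ be the nearest point projection onto $\Sigma$, and put
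$$F_1(X)=\tr\big(A(\pi X)(X-\pi X)\big)$$
near $\Sigma$. Then $F_1=0$ and $DF_1=A$ on $\Sigma$.

Let ${\cal P}(X)=\max\{\tr(BX):\Lambda^{-1}I\le B\le\Lambda I\}$ be Pucci's operator. Choose $r>0$ small and $\Lambda$ large, so that $\Lambda^{-1}I\le DF_1\le\Lambda I$ in the $2r$-neighborhood of $\Sigma$ and
$${\cal P}(N-N')\ge\|N-N'\|\quad\hbox{for }N,N'\in\Sigma.$$
The latter is possible by (2.10), since $D^2u$ is Lipschitz on $S^3$. Let ${\cal N}$ be the closed $\epsilon$-neighborhood of $\Sigma$. For small $\epsilon<r$,
$$F_1(X)-F_1(Y)\le{\cal P}(X-Y)\quad\hbox{for }X,Y\in{\cal N}.$$
Indeed, if $\|X-Y\|\le r$, we integrate $DF_1$ along the segment. If $\|X-Y\|>r$, the left side is $O(\epsilon)$ and the right side is at least $r-O(\epsilon)$.

Consequently the function
$$F_2(X)=\min_{Y\in{\cal N}}\big(F_1(Y)+{\cal P}(X-Y)\big)$$
equals $F_1$ on ${\cal N}$. Since ${\cal P}$ is subadditive, $F_2$ satisfies (2) with $C=\Lambda$. Let $\tilde F_2$ be a mollification of $F_2$. Let $\kappa$ be a smooth cutoff function with values in $[0,1]$, equal to $1$ near $\Sigma$ and supported in the interior of ${\cal N}$. Then $F=\kappa F_2+(1-\kappa)\tilde F_2$ is smooth and vanishes on $\Sigma$, and
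$$DF=\kappa\,DF_2+(1-\kappa)\,D\tilde F_2+(F_2-\tilde F_2)\,D\kappa.$$
For a fine enough mollification the last term is uniformly small, so $F$ is uniformly elliptic. \hfill$\square$

\medskip
A homogeneous $C^2$ solution $u$ of (1) in $\R^4\setminus\{0\}$ is a viscosity solution in all of $\R^4$. Indeed, let a $C^2$ function with Hessian $M$ at the origin touch $u$ from above there. By homogeneity, $Q(x)=\frac12\langle Mx,x\rangle\ge u(x)$ everywhere. Let $\mu\ge0$ be the minimum of $Q-u$ on $S^3$, attained at $x_0$. The function $Q-\mu|x|^2-u$ is nonnegative and vanishes at $x_0$. So $M\ge D^2u(x_0)$, and $F(M)\ge0$. Touching from below is treated in the same way.

\medskip
We now prove (ii). Inequality (2.10) persists, with $c/2$ in place of $c$, under perturbations of $u_\delta|_{S^3}$ that are small in $C^3(S^3)$. Let ${\cal U}$ be such a neighborhood. A function satisfying (2.10) is not a quadratic form, and Lemma 5 supplies the equation. Polynomials are dense in $C^3(S^3)$, so ${\cal U}$ contains polynomials. This proves (ii).

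\medskip
To prove (i), let $u=u_\delta$ and let $F$ be given by Lemma 5. We identify functions on $S^3$ with their homogeneous extensions. The operator
$$L\phi=\tr\big(DF(D^2u)\,D^2\phi\big)\big|_{S^3}$$
is elliptic on $S^3$. Let $E$ be the finite-dimensional space which describes its range in Proposition 1.

Consider the finite linear combinations $g$ of sines and cosines of linear forms on $S^2(\R^4)$. Since $D^2u$ is injective on $S^3$, the functions $g(D^2u)$ are dense in $C(S^3)$ by the Stone--Weierstrass theorem. In particular, no nonzero element of $E$ is orthogonal to all of them. So we can choose $g_1,\dots,g_l$ such that the map
$$(\phi,s)\mapsto L\phi+\sum s_jg_j(D^2u),\qquad C^{2,\alpha}(S^3)\times\R^l\to C^\alpha(S^3),$$
is onto. Its kernel is finite-dimensional, so it has a bounded right inverse $R$.

Let $F^\tau$ be the convolution of $F$ with the Gaussian of variance $\tau>0$, and let $F^0=F$. For $\tau>0$ the operator $F^\tau$ is real analytic and satisfies (2) with the same constant as $F$. As $\tau\to0$, it converges to $F$ locally uniformly with all derivatives. Put
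$$\Phi_\tau(\phi,s)=\Big(F^\tau+\sum s_jg_j\Big)(D^2u+D^2\phi)\Big|_{S^3}.$$
These maps into $C^\alpha(S^3)$ are of class $C^1$, and $\Phi_\tau\to\Phi_0$ in $C^1$ on bounded sets. Also $\Phi_0(0)=0$, and $D\Phi_0(0)R$ is the identity. Therefore, for small $\tau$, the map $f\mapsto f-\Phi_\tau(Rf)$ is a contraction of a fixed small ball of $C^\alpha(S^3)$, and its fixed point tends to zero with $\tau$. We obtain solutions $(\phi_\tau,s_\tau)\to0$ of $\Phi_\tau=0$.

Fix a small $\tau>0$. The functions $g_j$ are real analytic and have bounded gradients, so $F^\tau+\sum s_{\tau,j}g_j$ is real analytic and uniformly elliptic. The homogeneous function $u+\phi_\tau$ solves the corresponding equation in $\R^4\setminus\{0\}$, hence in $\R^4$ in the viscosity sense. It is real analytic away from the origin by Proposition 2. Its Hessian is uniformly close to $D^2u$, so it is not constant. Theorem 1 is proved. \hfill$\square$

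\medskip
Finally, we prove the Corollary. A homogeneous function which is twice differentiable at the origin is a quadratic form. So for $n\le2$ there are no examples, since all solutions are classical [N]. For $n=3$, the first derivatives of a homogeneous solution which is smooth away from the origin have order one, belong to $W^{2,2}_{loc}(\R^3)$, and solve the linearized equation. They are linear by Proposition 3.

For $n=4$, take a polynomial $\varphi\in{\cal U}$ and the corresponding $F$. The unique viscosity solution of (3) in the unit ball is $|x|^2\varphi(x/|x|)$, and it is not twice differentiable at the origin. \hfill$\square$

\bigskip
\centerline{REFERENCES}

\medskip\noindent
[BOS] A. Bhattacharya, G. Orriols, A. Skorobogatova, {\it Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.

\medskip\noindent
[CC] L. Caffarelli, X. Cabr\'e, {\it Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., Providence, R.I., 1995.

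\medskip\noindent
[C1] B. Chu, {\it Nirenberg's theorem and singular solutions from traceless symmetric matrices}, arXiv:2609.25416.

\medskip\noindent
[C2] B. Chu, {\it Singular solutions from simple Euclidean Jordan algebras}, arXiv:2611.04378.

\medskip\noindent
[GT] D. Gilbarg, N. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, Berlin, 1983.

\medskip\noindent
[HNY] Q. Han, N. Nadirashvili, Y. Yuan, {\it Linearity of homogeneous order-one solutions to elliptic equations in dimension three}, Comm. Pure Appl. Math. 56 (2003), 425--432.

\medskip\noindent
[M] C. B. Morrey, {\it On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. 80 (1958), 198--218.

\medskip\noindent
[MS] C. Mooney, O. Savin, {\it Non $C^1$ solutions to the special Lagrangian equation}, arXiv:2303.14282.

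\medskip\noindent
[N] L. Nirenberg, {\it On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953), 103--156.

\medskip\noindent
[NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t, {\it A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\medskip\noindent
[NV1] N. Nadirashvili, S. Vl\u adu\c t, {\it Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\medskip\noindent
[NV2] N. Nadirashvili, S. Vl\u adu\c t, {\it On axially symmetric solutions of fully nonlinear elliptic equations}, arXiv:1003.0032.

\medskip\noindent
[NV3] N. Nadirashvili, S. Vl\u adu\c t, {\it Homogeneous solutions of fully nonlinear elliptic equations in four dimensions}, Comm. Pure Appl. Math. 66 (2013), 1653--1662.

\end{document}
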